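\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{difficulty}[theorem]{The difficulty}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\PC}{\mathrm{PC}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}

\title[Smooth Julia sets]{Smooth Julia sets of endomorphisms of projective spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Fatou's theorem on smooth Julia sets to several variables.
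If the support of the equilibrium measure of an endomorphism of $\P^2$ is somewhere a
smooth submanifold of positive codimension, then the endomorphism is real, or of Chebyshev type,
or the suspension of a Latt\`es map. On $\P^k$ we settle the cases of smallest dimension and
of real hypersurfaces, and we prove that only the real case occurs
when there is no totally invariant subvariety.
\end{abstract}
\subjclass[2020]{32H50, 37F80, 32V40}
\keywords{endomorphism, Julia set, Latt\`es map, totally invariant subvariety}
\maketitle

\section{Introduction}

All varieties in this paper are complex. We consider {\it endomorphisms} $f : \P^k \to \P^k$,
given by $k+1$ forms of degree $d \ge 2$ without common zero. By the {\it Julia set} $J$ of $f$
we mean the support of its measure of maximal entropy. We say that $J$ is
{\it somewhere smooth of dimension $m$} if, for some open set $U$, the intersection $J \cap U$ is
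a non-empty $C^{\infty}$ submanifold of real dimension $m$.

Here are four kinds of examples. A {\it Latt\`es map} is an endomorphism induced by an affine
self-map of a complex torus which has $\P^k$ as its quotient by a finite group; then $J = \P^k$.
If a real rational function has Julia set $\P^1(\R)$, then the Julia set of its $k$-th symmetric power
consists of the real binary forms with real roots, and has interior in $\P^k(\R)$.
We call $f$ {\it of Chebyshev type} if there are a crystallographic group $\Gamma$ of $\R^k$,
a holomorphic map $\Psi : \C^k \to \P^k$ identifying $\C^k/\Gamma$ with a Zariski-open set,
and a real affine map $\eta$, such that $f \circ \Psi = \Psi \circ \eta$ and $J = \Psi(\R^k)$;
the map $[x_0^d : \cdots : x_k^d]$ is one.
Finally, write $\C^{k+1} = V_1 \oplus V_2$ with $V_i \ne 0$, and let $x \in V_1$, $y \in V_2$.
We call $f$ a {\it join of two Latt\`es maps} if either
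$f = [A(x) : B(y)]$ where $A$ and $B$ induce Latt\`es maps,
or $f = [A(y) : B(x)]$ where $A \circ B$ and $B \circ A$ do.
The self-map of $\P^0$ counts here as a Latt\`es map.

Fatou \cite{Fa} proved that if the Julia set of a rational function is somewhere a smooth curve,
then it lies on a circle; see also \cite{ES}. Our problem is to find the
corresponding statement for $k \ge 2$.
The closest earlier work is that of Berteloot and Loeb \cite{BL1}, \cite{BL2}, continued by Dupont \cite{Du}.
It concerns {\it homogeneous} polynomial maps of $\C^k$: the basin of the origin has a piece of
spherical boundary exactly when the induced map of $\P^{k-1}$ is Latt\`es.
For H\'enon maps, Bedford and Kim \cite{BK} showed that the Julia sets $J^{\pm}$ are never smooth manifolds.
We know of no earlier result for arbitrary endomorphisms, even of $\P^2$.

Theorem \ref{ThP2} below solves the problem on $\P^2$. It follows from Theorems \ref{Thhyp}
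and \ref{Threal}, which hold in every dimension. Theorem \ref{Thgen} solves it on $\P^k$
for all maps without totally invariant subvarieties.

\begin{theorem}\label{ThP2}
Let $f$ be an endomorphism of $\P^2$ whose Julia set is somewhere smooth of dimension $m < 4$.
In suitable coordinates, one of the following holds.
\begin{itemize}
\item[(1)] $m = 2$, $f$ has real coefficients, and $J \subseteq \P^2(\R)$.
\item[(2)] $m = 2$, and $f$ is of Chebyshev type.
\item[(3)] $m = 3$, and $f = [P(x, y) : Q(x, y) : z^d]$ with $[P : Q]$ a Latt\`es map of $\P^1$.
\end{itemize}
\end{theorem}

The circle symmetry visible in (3) is part of the hypothesis in \cite{BL1}.
Producing it is the main work in the next theorem, where nothing is assumed on the Levi form.

\begin{theorem}\label{Thhyp}
Let $f$ be an endomorphism of $\P^k$ with $k \ge 2$. Then $J$ is somewhere a smooth real hypersurface
if and only if $f$ is a join of two Latt\`es maps.
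\end{theorem}

A subset $Z$ is {\it totally invariant} if $f^{-1}(Z) = Z$.

\begin{theorem}\label{Threal}
Let $f$ be an endomorphism of $\P^k$ whose Julia set is somewhere smooth of dimension $m$.
Then $m \ge k$. If $m = k$, we have:
\begin{itemize}
\item[(1)] If $f$ has no totally invariant hypersurface, then in suitable coordinates $f$ has real
coefficients and $J \subseteq \P^k(\R)$.
\item[(2)] If $f$ has a $($possibly reducible$)$ totally invariant hypersurface, then $f$ is of Chebyshev type.
\end{itemize}
\end{theorem}

For most endomorphisms, Fatou's conclusion carries over unchanged.

\begin{theorem}\label{Thgen}
Let $f$ be an endomorphism of $\P^k$ with no non-empty proper totally invariant algebraic subset.
Suppose that $J$ is somewhere smooth of dimension $m < 2k$.
Then $m = k$, and in suitable coordinates $f$ has real coefficients and $J \subseteq \P^k(\R)$.
\end{theorem}

\begin{remark}
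(1) For $k \ge 3$ and $k < m < 2k-1$, Theorem \ref{Thgen} shows that $f$ has a proper totally invariant
algebraic subset. We do not classify the maps in this range. Joins of three or more Latt\`es maps give examples.

(2) We use $C^{\infty}$ smoothness, and make no claim about finite smoothness.
\end{remark}

\begin{difficulty}
As in \cite{Fa}, \cite{BL2} and \cite{DS1}, we pull everything back by the Poincar\'e map
$\Psi : \C^k \to \P^k$ of a repelling point. Then $J$ becomes a real algebraic manifold $M$.
The first difficulty is to come down again. An object attached to $M$ is known to be compatible with
$\Psi$ only near $M$, and $\Psi$ is not a covering, so paths need not lift. Lemma \ref{desc} deals with this.
The second is that for $k \ge 3$ the Levi form may be indefinite or degenerate, and there is no
a priori reason for $M$ to be a quadric. We combine Webster's reflection method \cite{We} with a
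normal family argument of Ueda \cite{Ue} to show that the local symmetries of $\Psi$ are polynomial
when $M$ is of finite type; see Lemma \ref{bdd} and Proposition \ref{rat}.
\end{difficulty}

\begin{question}
Suppose that $J$ is somewhere smooth of dimension $m$ with $k < m < 2k-1$. Is $f$, on a Zariski-open set,
a finite quotient of an endomorphism of a $(\C^*)^{2k-m}$-bundle over an abelian variety?
\end{question}

For background on the dynamics of $f$ we refer to \cite{DS3}, and for CR geometry to \cite{BER2}.

\section{Preliminary results}

\begin{setup}\label{conv}
{\bf Conventions}

Let $F : \C^{k+1} \to \C^{k+1}$ be a lift of $f$ and $G := \lim d^{-n} \log \|F^n\|$.
Outside $0$, the function $G$ is continuous and plurisubharmonic (psh), $G \circ F = dG$,
and $G - \log\|\cdot\|$ is bounded. It is a potential of the {\it Green current} $T$ on $\P^k$.
We have $J = \operatorname{Supp} \mu$ with $\mu := T^k$.
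A function $\varphi \not\equiv -\infty$ is {\it $T$-psh} if its sum with a local potential of $T$ is psh.

Denote by $\PC$ the union of the critical values of all the $f^n$, a countable union of hypersurfaces.
Denote by $E$ the largest proper totally invariant algebraic subset (see (F3) below),
by $D$ the union of its components of codimension one, and put $X := \P^k \setminus E$.
Since $f$ is finite, it permutes the components of $D$, and $f^{-1}(D) = D$.
None of these objects changes when $f$ is replaced by a power.

A {\it foliation} is a singular holomorphic foliation whose leaves have dimension between $1$ and $k-1$.
\end{setup}

\begin{setup}\label{facts}
{\bf Known facts}

We use the results below; (F1)--(F3) are all in \cite[\S 1]{DS3}.
\begin{itemize}
\item[(F1)] $f^{-1}(J) = J$ and $f_*\mu = \mu$. Every $T$-psh function is $\mu$-integrable,
and $\mu$ gives no mass to a proper local analytic subset.
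\item[(F2)] The repelling periodic points lying in $J$ are dense in $J$ (cf.\ \cite{BD1}).
\item[(F3)] The set $E$ exists, and $d^{-kn}(f^n)^*\delta_a \to \mu$ for every $a \in X$.
\item[(F4)] Let $Z$ be a real segment in an affine chart, disjoint from $\PC$, and let $\varepsilon > 0$.
Then all but $o(d^{kn})$ of the $d^{kn}$ lifts of $Z$ by $f^n$ have diameter $< \varepsilon$.
This is the lemma on inverse branches of \cite{BD2}, applied to thin discs around $Z$ in its complex line.
\item[(F5)] If $E = \emptyset$, then $T$ is the only positive closed $(1,1)$-current $S$ of mass one
with $f^*S = dS$ \cite{DS2}.
\item[(F6)] If $T$ is a smooth strictly positive form on a non-empty open set, then $f$ is Latt\`es.
Conversely, the Green current of a Latt\`es map pulls back to a translation-invariant form on the torus \cite{BL2}.
\item[(F7)] A $T$-psh function on $\P^k$ which is $\le 0$ $\mu$-almost everywhere is $\le 0$
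(the domination principle; see \cite[\S 2]{BEGZ}).
\end{itemize}
\end{setup}

\begin{lemma}\label{pot}
$ $
\begin{itemize}
\item[(1)] Let $\varphi$ be $T$-psh on $\P^k$ with $\varphi \circ f = d\varphi$. Then $\varphi \le 0$, and $\varphi = 0$ on $J$.
\item[(2)] Suppose $D \ne \emptyset$. Then $J \cap D = \emptyset$, and there is a continuous exhaustion
function $g \ge 0$ on $\P^k \setminus D$ with $dd^c g = T$, $g \circ f = d g$ and $g|J = 0$.
Every regular function $b$ on $\P^k \setminus D$ satisfies $\log|b| \le C(1+g)$ for some $C$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) The numbers $\sup \varphi$ and $\int \varphi \, d\mu$ are finite and equal to $d$ times themselves, so both vanish.
Hence the open set $\{\varphi < 0\}$ has measure zero and misses $J$.

(2) Let $f^s$ fix each component of $D$. A suitable reduced equation $\Theta$ of $D$ satisfies
$\Theta \circ F^s = \Theta^{d^s}$. Put $g_0 := G - (\log|\Theta|)/\deg \Theta$ and apply (1) to $-g_0$ and $f^s$.
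Then $g := s^{-1} \sum_{j=0}^{s-1} d^{-j} g_0 \circ f^j \ge g_0/s$ has the required properties.
\end{proof}

The first step in the proof below is familiar from the study of invariant foliations on surfaces; cf.\ \cite{FP}.

\begin{lemma}\label{fol}
Let $\cF$ be a foliation on $\P^k$ with $f^*\cF = \cF$. Then we have:
\begin{itemize}
\item[(1)] $E \ne \emptyset$.
\item[(2)] $T$ vanishes on every holomorphic disc which lies in $J$ and in a leaf of the regular part of $\cF$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $c$ be the codimension of $\cF$. It is defined by some $\omega \in H^0(\P^k, \Omega^c(l))$ with zeros in
codimension $\ge 2$, and necessarily $l > 0$. So $f^*\omega = \theta \omega$ for a form $\theta \neq 0$ of degree $(d-1)l > 0$.
Let $C$ be the divisor of $\theta$.

At a general point of any hypersurface, and at its image, $\cF$ is regular. In foliated charts $(s, t)$, with
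plaques $s = \text{const}$, we have $f = (f_1(s), f_2(s, t))$, and $\theta$ is a unit times the Jacobian of $f_1$.
Thus $C$, and inductively each $(f^n)^*C$, is tangent to $\cF$.

Let $S$ be a cluster value of the Ces\`aro means of $d^{-n}(f^n)^*[C]/\deg C$. It has mass one and $f^*S = dS$.
In every foliated chart it is the pullback of a current in the variables $s$, so it has a potential depending on $s$ only.
If $S = T$, then $\mu$ vanishes on the regular part of $\cF$, contrary to (F1). So (1) follows from (F5).

Write $S = T + dd^c\varphi$. Then $\varphi \circ f - d\varphi$ is constant, and we may take it to be zero.
By Lemma \ref{pot}, $\varphi$ vanishes on a disc as in (2). The potential of $S$ is then finite and constant
on that disc, and (2) follows.
\end{proof}

\begin{setup}\label{Poin}
{\bf The Poincar\'e map}

Let $p \in J \cap X$ be a repelling fixed point, with eigenvalues $\lambda_1, \dots, \lambda_k$.
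Give the coordinate $x_j$ of $\C^k$, and its conjugate, the {\it weight} $a_j := \log|\lambda_j| > 0$,
and put $\Delta_t := \operatorname{diag}(e^{a_j t})$ for $t \in \R$.
{\it Homogeneous} will refer to these weights. Note that $k$ homogeneous polynomials with independent
differentials at $0$ define a polynomial automorphism, because the local inverse is homogeneous too.

By the Poincar\'e--Dulac theorem, there are a polynomial automorphism $N$ commuting with all $\Delta_t$ and a
local biholomorphism $\Psi : (\C^k, 0) \to (\P^k, p)$ such that
$$f \circ \Psi = \Psi \circ N.$$
On the homogeneous polynomials of weight $a$, every eigenvalue of $N^*$ has modulus $e^a$. So the coefficients
of $(\Delta_{-1}N)^{\pm n}$ grow polynomially in $n$. Hence, for $\varepsilon > 0$ and balls $B_1, B_2$ centred at $0$,
\begin{equation}\label{grow}
\Delta_{(1-\varepsilon)n} B_1 \subset N^n B_2, \qquad N^n B_1 \subset \Delta_{(1+\varepsilon)n} B_2 \qquad (n \gg 0).
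\end{equation}
The formula $\Psi = f^n \Psi N^{-n}$ extends $\Psi$ to $\C^k$. This map is open with discrete fibres, and
its image is $X$ by (F3). Put
$$M := \Psi^{-1}(J), \quad \text{so that } N(M) = M.$$
Fix a ball $B$ centred at $0$ on which $\Psi$ is injective.

Call $x \in \C^k$ {\it good} if $\Psi(x) \notin \PC$. Then $\Psi$ is locally biholomorphic at $x$.
Good points are dense in $\C^k$, and in $M$ by (F1). If $x, y$ are good and $\Psi(x) = \Psi(y)$, the
{\it deck germ} $\gamma_{x,y}$ is the germ sending $x$ to $y$ with $\Psi \circ \gamma_{x,y} = \Psi$.
It is {\it along $M$} if $x \in M$, in which case it preserves $M$.
\end{setup}

\begin{lemma}\label{curve}
Let $Y \subset \C^k$ be an irreducible algebraic curve. Then $\Psi^*T$ does not vanish on the
complement in $Y$ of a discrete set.
\end{lemma}

\begin{proof}
Write $T = \omega + dd^c v$ with $\omega$ the Fubini--Study form and $v$ continuous.
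If the lemma fails, then $-v \circ \Psi$ is bounded and subharmonic on the normalization of $Y$, hence constant.
So $\Psi^*\omega$ vanishes on $Y$, and $Y$ lies in a fibre of $\Psi$. But the fibres are discrete.
\end{proof}

The next lemma is used for all four theorems. Inverse branches serve a related purpose, in dimension one, in \cite{DFG}.

\begin{lemma}\label{desc}
$ $
\begin{itemize}
\item[(1)] Every deck germ has the form $\gamma_2^{-1} \circ \gamma_1$, where each $\gamma_i$ is an analytic
continuation of a deck germ along $M$.
\item[(2)] Let $H$ be a meromorphic function on $\C^k$, or a holomorphic map $\C^k \to \P^k$, which is invariant
under the deck germs along $M$. Then $H = h \circ \Psi$ with $h$ meromorphic, respectively holomorphic, on $X$.
\item[(3)] Suppose $D = \emptyset$. A foliation on $\C^k$ which is invariant under $N$ and under the deck germs
along $M$ is the pullback of a foliation $\cF$ on $\P^k$ with $f^*\cF = \cF$.
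\end{itemize}
\end{lemma}

\begin{proof}
(1) Let $x_1, x_2$ be good points with the same image $a$. The non-critical locus of $\Psi$ is connected.
So we can join $x_i$ to a good point of $M$ by a path $\alpha_i$ for which $\Psi \circ \alpha_i$ consists
of finitely many real segments in affine charts. Since $\PC$ is a countable union of sets of real codimension two,
a general choice of the intermediate vertices makes these segments miss $\PC$.

Let $U \Subset \Psi(B)$ be a neighbourhood of $p$. By (F3), a proportion at least $\mu(U) - o(1)$ of the points of
$f^{-n}(a)$ lies in $U$, and $\mu(U) > 0$. By (F4), for large $n$ there is thus a point $b \in f^{-n}(a) \cap U$
such that the $f^n$-lifts of both paths $\Psi \circ \alpha_i$ starting at $b$ stay in $\Psi(B)$.
Apply $N^n \circ (\Psi|B)^{-1}$ to these lifts. We get paths $\beta_1, \beta_2$ with a common origin $y$
and $\Psi \circ \beta_i = \Psi \circ \alpha_i$. The germs $\gamma_{\alpha_i(t), \beta_i(t)}$ continue
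$\gamma_{x_i, y}$ to a deck germ along $M$, and $\gamma_{x_1, x_2} = \gamma_{x_2, y}^{-1} \circ \gamma_{x_1, y}$.

(2) By (1), $H$ is invariant under all deck germs. Near any point, $\Psi$ is a finite branched covering.
The normalized trace $h$ of $H$ (or of its local coordinates) satisfies $h \circ \Psi = H$ at good points, hence
everywhere. These local definitions agree outside $\PC$, so they glue.

(3) In an affine chart of $\P^k$, take the ratios of the Pl\"ucker coordinates of the images under $d\Psi$ of
the tangent spaces of the foliation. By (2) they descend to $X$. They extend meromorphically to $\P^k$ because
$E$ has codimension $\ge 2$.
\end{proof}

Let $\cA$ be the group of polynomial automorphisms $\delta$ of $\C^k$ such that all terms of $x_j \circ \delta$
have weight $\le a_j$, for every $j$. It is a closed subgroup of the linear group of the space of polynomials of
weight $\le \max a_j$, and it contains $N$.
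Let $\Gamma$ be the group of birational self-maps $\gamma$ of $\C^k$ with $\Psi \circ \gamma = \Psi$.
Since $N \Gamma N^{-1} \subseteq \Gamma$, the union
$$\Gamma_{\infty} := \bigcup_{n \ge 0} N^{-n} \Gamma N^n$$
is a group normalized by $N$.

\begin{lemma}\label{bdd}
There is a ball $B' \subset B$ centred at $0$ such that every $\delta \in \Gamma_{\infty}$ satisfies:
\begin{itemize}
\item[(1)] If $\delta$ is regular at a point of $B'$ and sends it into $B'$, then $\delta$ is holomorphic on $B'$
and $\delta(B') \subseteq B$.
\item[(2)] $\delta$ lies in $\cA$ and preserves $M$ and $\Psi^*T$.
\end{itemize}
\end{lemma}

\begin{proof}
We follow Ueda's argument \cite{Ue} for inverse branches.
Lift $\Psi$ to $\widehat\Psi : \C^k \to \C^{k+1} \setminus \{0\}$ and put $u := G \circ \widehat\Psi$.
Let $\delta \in N^{-n}\Gamma N^n$, so that $f^n \Psi \delta = f^n \Psi$. Outside the poles of $\delta$, the map
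$\Psi\delta$ has local lifts $\Phi$ with $F^n \circ \Phi = F^n \circ \widehat\Psi$, unique up to $d^n$-th roots of unity.
They satisfy $G \circ \Phi = u$. Hence
$$C^{-1} e^{u} \le \|\Phi\| \le C e^{u},$$
with $C$ independent of $\delta$. The monomials of degree $d^n$ in $\Phi$ are single-valued and locally bounded,
so they extend to $\C^k$, without common zero. As $\C^k$ is simply connected, $\Phi$ itself extends to an entire map.
Thus all the maps $\Psi\delta$ extend holomorphically to $\C^k$, are equicontinuous at $0$, and pull $T$ back to $dd^c u = \Psi^*T$.

(1) By equicontinuity, we can take $B'$ so small that $\Psi\delta(B') \subseteq \Psi(B)$ whenever $\Psi\delta(B')$
meets $\Psi(B')$. Then $(\Psi|B)^{-1} \circ \Psi\delta$ is holomorphic on $B'$ and agrees with $\delta$ near the given point.

(2) For large $n$, (1) applies to $N^{-n}\delta N^n$. So $\delta$ is holomorphic on $N^nB'$ and maps it into $N^nB$.
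Thus $\delta$ is polynomial, and so is $\delta^{-1}$. By \eqref{grow} and Cauchy's inequalities, the terms of
$x_j \circ \delta$ have weight at most $a_j(1+\varepsilon)/(1-\varepsilon)$ for all small $\varepsilon > 0$.
So $\delta \in \cA$. It preserves $M$ because $\Gamma$ and $N$ do.
\end{proof}

The lemma below is a variant of a result of Kim and Yoccoz \cite{KY} on CR contractions.

\begin{lemma}\label{alg}
Suppose that, near $p$, $J$ is a $C^{\infty}$ submanifold of codimension $e$. Then
$M = \{\rho_1 = \dots = \rho_e = 0\}$ for homogeneous real polynomials $\rho_i$ with independent differentials at $0$.
In particular, $M$ is a connected real algebraic submanifold.
\end{lemma}

\begin{proof}
Let $I$ be the ideal of real formal power series which vanish on the formal germ of $M$ at $0$.
It is closed in the adic topology and $N^*$-stable. Modulo the terms of weight above any given bound, the weight
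decomposition is the decomposition by the moduli of the eigenvalues of $N^*$. So $I$ contains the homogeneous components
of its elements. Let $I_a$ be its part of weight $a$, a finite-dimensional $N^*$-stable space.
Among the components of the Taylor series of local equations of $M$, choose $\rho_1, \dots, \rho_e$ with independent
differentials at $0$.

Let $\rho \in I_a$ and $x \in M$. Then $\rho(x) = (\rho \circ N^n)(N^{-n}x)$. The norm of $\rho \circ N^n \in I_a$
grows at most exponentially, $N^{-n}x \in M$ tends to $0$ exponentially, and the elements of $I_a$ vanish on $M$ to
infinite order at $0$. Hence $\rho(x) = 0$.

Let $Z$ be the common zero set of all the $I_a$. We have $M \subseteq Z \subseteq \{\rho_1 = \dots = \rho_e = 0\}$, and
the three sets agree near $0$ by dimension. The first two are $N$-invariant and the last two are $\Delta_t$-invariant.
So all three are equal.
\end{proof}

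\section{Proof of Theorems}

Throughout this section, except for the converse part of Theorem \ref{Thhyp}, $J$ is somewhere smooth of dimension $m < 2k$.
We first choose the point $p$, and then prove two propositions on which the theorems rest.

\begin{setup}\label{choice}
{\bf The choice of $p$, and Segre varieties}

By (F1), (F2) and Lemma \ref{alg}, some non-empty open piece $M_0 \subset X$ of $J$ is a real-analytic submanifold.
After shrinking, it is CR. If it were not generic, it would lie locally in a proper complex submanifold, contrary to (F1).
So $M_0$ is generic, and
$$m \ge k.$$
Its CR dimension is $r := m - k$ and its codimension is $e := k - r \ge 1$. Shrinking $M_0$ further, we may assume:
\begin{itemize}
\item[(a)] $M_0$ is finitely nondegenerate either everywhere or nowhere;
\item[(b)] the complex tangent fields of $M_0$ and their iterated brackets span a subbundle of $TM_0$ of constant corank $c$.
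\end{itemize}
Thus $0 \le c \le e$, and $c = 0$ means finite type.
Take a repelling periodic point $p \in M_0$, replace $f$ by a power fixing $p$, and use the notation of \ref{Poin}.
The original map and its degree will be written $f_0$ and $d_0$.
Since $N(M) = M$, properties (a) and (b) hold on all of $M$.

Let $\cM := \{(x, \xi) \,;\, \rho_i(x, \xi) = 0 \text{ for all } i\}$ be the complexification of $M$, where $\xi$ stands for $\bar x$.
As $M$ is generic, we can split the coordinates as $x = (z, w)$, $\xi = (\zeta, \omega)$ in $\C^r \times \C^e$, so that
the equations can be solved for $w$ near $0$. The solution is homogeneous, hence polynomial. By $\Delta_t$-invariance,
$$\cM = \{w = Q(z, \xi)\} = \{\omega = \overline Q(\zeta, x)\}.$$
The {\it Segre varieties} $\Sigma_{\xi} := \{x \,;\, (x, \xi) \in \cM\}$ and $\Sigma'_x := \{\xi \,;\, (x, \xi) \in \cM\}$
are polynomial graphs over $\C^r$. Let $\Lambda(x)$ be the list of coefficients of the polynomial map
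$\overline Q(\cdot, x)$. Its entries are homogeneous polynomials in $x$, and $\Lambda(x) = \Lambda(x')$
if and only if $\Sigma'_x = \Sigma'_{x'}$.
Finite nondegeneracy of $M$ at $x$ says precisely that $\Lambda$ is an immersion at $x$; see \cite[Ch.~XI]{BER2}.

If $\gamma$ is a local biholomorphism preserving $M$, then $\gamma \times \bar\gamma$ preserves $\cM$.
So $\bar\gamma$ carries pieces of $\Sigma'_x$ into $\Sigma'_{\gamma(x)}$.
\end{setup}

\begin{proposition}\label{nondeg}
$M$ is finitely nondegenerate, and $x$ is a polynomial function of $\Lambda(x)$.
\end{proposition}

\begin{proof}
Suppose that $M$ is nowhere finitely nondegenerate. As $M$ is generic, $\Lambda$ has rank $< k$ on all of $\C^k$.
It is non-constant, so its fibres define a foliation. This foliation is invariant under $N$ and under the deck germs along $M$.

The fibre through a point $x \in M$ lies in $M$. Indeed, if $\Sigma'_{x'} = \Sigma'_x$, then $(x', \bar x) \in \cM$.
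Conjugating, we get $\bar x' \in \Sigma'_x = \Sigma'_{x'}$, that is, $x' \in M$.
Take a general $x \in M$ and an irreducible algebraic curve $Y$ through $x$ in that fibre. Then $\Psi(Y) \subseteq J$.

If $D \ne \emptyset$, the potential $g$ of Lemma \ref{pot} vanishes on $\Psi(Y)$. This contradicts Lemma \ref{curve}.
If $D = \emptyset$, Lemma \ref{desc} (3) gives an invariant foliation $\cF$ on $\P^k$.
At $x$, and hence on $Y$ outside a discrete set, $\Lambda$ has maximal rank and $\Psi$ is a local biholomorphism
into the regular part of $\cF$. Now Lemma \ref{fol} (2) contradicts Lemma \ref{curve}.

So $k$ of the entries of $\Lambda$ have independent differentials at $0$. They define a polynomial automorphism.
\end{proof}

\begin{proposition}\label{rat}
Suppose $c = 0$. Then every deck germ belongs to $\Gamma$, and hence to $\cA$.
\end{proposition}

\begin{proof}
By Lemmas \ref{desc} (1) and \ref{bdd}, it suffices to show that a deck germ $\gamma$ at a point $x_0 \in M$ is rational;
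the same then holds for its inverse.

{\bf Step 1}. {\it $\gamma$ is algebraic.}
A local biholomorphism preserving a connected generic real algebraic submanifold, which is holomorphically nondegenerate
and of finite type, is algebraic \cite{BER1}. Finite nondegeneracy implies holomorphic nondegeneracy, so this applies to $M$.

{\bf Step 2}. {\it For $\xi$ near $\bar x_0$, the restriction $\gamma|\Sigma_{\xi}$ is rational.}
Fix $l \ge \deg Q$. For $x \in \Sigma_{\xi}$, the graph $\Sigma'_x$ passes through $\xi$, and its $l$-jet there is
polynomial in $x$. The germ of $\bar\gamma$ at $\xi$ acts rationally on $l$-jets of submanifolds.
So the $l$-jet of $\Sigma'_{\gamma(x)}$ at the fixed point $\bar\gamma(\xi)$ is rational in $x \in \Sigma_\xi$.
This jet determines $\Lambda(\gamma(x))$ linearly. Now apply Proposition \ref{nondeg}.

{\bf Step 3}. Let $W \to \C^k$ be the normalization of $\C^k$ in the field generated by the components of $\gamma$,
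and suppose that its degree is $> 1$. Since $\C^k$ is simply connected, purity shows that the branch locus is a
non-empty hypersurface $\{b = 0\}$.

The variety $W \times_{\C^k} \cM \cong W \times \C^r$ is normal and irreducible. So its fibre over a general $\xi$ is normal,
and monodromy permutes the components of this fibre transitively. They therefore have the same degree over
$\Sigma_{\xi} \cong \C^r$, and this degree is one by Step 2. The fibre is thus a disjoint union of copies of $\Sigma_{\xi}$.
Hence $b$ has no zero on $\Sigma_{\xi}$, and is constant there.

It follows that $b(x) = b'(\xi)$ on $\cM$ for some polynomial $b'$. So both $b$ and $\bar b$ are CR functions on $M$,
and $b$ is killed by all complex tangent fields and their brackets. As $c = 0$, it is constant on $M$, hence on $\C^k$.
This contradiction proves the proposition.
\end{proof}

\begin{setup}
{\bf Proof of Theorem \ref{Threal}}
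\end{setup}

We saw in \ref{choice} that $m \ge k$. Let $m = k$, so $r = 0$. Then $\iota(x) := Q(\bar x)$ is an antiholomorphic
involution of $\C^k$ with fixed set $M$. By the identity principle, it commutes with the deck germs along $M$.
Lemma \ref{desc} (2), applied to the conjugate of $\Psi \circ \iota$, gives an antiholomorphic involution $\sigma$ of $X$ with
$\sigma \circ \Psi = \Psi \circ \iota$. It fixes $J \cap X$ pointwise. So it commutes with $f_0$ on $M_0$, and hence on $X$.

Suppose $D = \emptyset$. Then the conjugate of $\sigma$ is an isomorphism between complements of algebraic subsets of codimension
$\ge 2$ in $\P^k$, so it is linear. An antiholomorphic involution of $\P^k$ with a fixed point is the standard conjugation
in suitable coordinates. This proves (1).

From now on, suppose $D \ne \emptyset$. Let $g$ be given by Lemma \ref{pot} for $f_0$, and put $u := g \circ \Psi$.
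The real and imaginary parts of the $x_j|M$ extend to homogeneous holomorphic polynomials. Taking $k$ of them as coordinates,
we may assume that $M = \R^k$. Then $N$ is real, $u \ge 0$ is psh, $u|\R^k = 0$, and $u \circ N = d u$.

\begin{claim}\label{lin}
For some $C > 0$, we have $C^{-1}|\im x| \le u(x) \le C|\im x|$ near $0$.
\end{claim}

\begin{proof}
For the upper bound, restrict $u$ to a half-disc of fixed radius, centred at $\re x$, in the complex line of direction $\im x$.
There $u$ is bounded and vanishes on the diameter, and we majorize it by a multiple of the harmonic measure of the semicircle.

For the lower bound, note that the psh function $g \circ \sigma$ extends across $E \setminus D$, which has codimension $\ge 2$.
So it is bounded by some $C_1$ on the compact set $\{g \le 1\}$. A point with $g \le d^n$ is the image under $f^n$ of
a point with $g \le 1$, so $g \circ \sigma \le C_1 d^n$ there. Thus $g \circ \sigma \le C_1(1 + d g)$ on $X$.

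Let $b$ be a regular function on $\P^k \setminus D$, scaled so that $|b| \le 1/4$ on $J$, and put
$\beta := b + \overline{b \circ \sigma}$. This function is holomorphic on $X$ and equals $2\re b$ on $J \cap X$.
Let $v$ be the composite of $\beta$ with the Green function of the segment $[-1, 1]$. Then $v$ is psh on $X$, vanishes on $J \cap X$,
and satisfies $v \le C_2(1+g)$. So $v/C_2 - g$ extends to a $T$-psh function on $\P^k$, which is $\le 0$ by (F7).
Hence $g \ge C_3^{-1}|\im \beta|$ near $p$. The functions $\beta \circ \Psi$ are real on $\R^k$, and $k$ of them have
independent differentials at $0$. The claim follows.
\end{proof}

Apply the claim and the identity $u \circ N^{-n} = d^{-n}u$ at the points $i\varepsilon y$, with $y \in \R^k$ and $\varepsilon \to 0$.
We find that the linear part of $N$, divided by $d$, generates a bounded group. So all weights are equal and $N$ is linear.
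The inequalities of the claim then hold on all of $\C^k$.

If a psh function $u$ satisfies $u(x) \le C|\im x|$, then $u(tx)/t \to h(\im x)$ in $L^1_{\rm loc}$ as $t \to +\infty$,
for a convex positively homogeneous function $h$ \cite[\S 16.2]{Ho}.
In our case $u(d^nx)/d^n = u((N/d)^{-n}x)$, and $(N/d)^{-n} \to \mathrm{id}$ along a subsequence. Therefore
$$u(x) = h(\im x).$$
By the claim, the group of linear maps preserving $h$ is compact. Give $\R^k$ a Euclidean metric invariant under this group.

A deck germ along $M$ is real and preserves $u$, so its differentials at real points preserve $h$.
It is thus a local Euclidean isometry, hence affine. By Lemma \ref{desc} (1), all deck germs lie in the group $\Gamma_0$ of
Euclidean isometries preserving $\Psi$. This group is discrete, since $\Psi$ is injective on $B$.
It acts properly on $\C^k$, and transitively on the good fibres of the open map $\Psi$, hence on all fibres. So $\C^k/\Gamma_0 \cong X$.

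For a good point $x_0 \in M$, (F3) shows that the sets $N^{-n}(\Gamma_0 x_0) = \Psi^{-1}(f^{-n}(\Psi(x_0)))$ meet any given
ball of $\R^k$ for all large $n$. So $\Gamma_0 x_0$ is not within bounded distance of a proper affine subspace.
By Bieberbach's theorem, $\Gamma_0$ is crystallographic. The set $\Psi(\R^k) = J \cap X$ is then compact, and equals $J$.

Finally, near a general point of $M$, lift $f_0$ to a germ $\eta$ with $\Psi \circ \eta = f_0 \circ \Psi$.
It is real and $u \circ \eta = d_0 u$. So $\eta/d_0$ is a local isometry, and $\eta$ is affine.
This proves Theorem \ref{Threal}.

\begin{setup}
{\bf Proof of Theorem \ref{Thgen}}
\end{setup}

Here $E = \emptyset$. By Theorem \ref{Threal}, we need only exclude $r \ge 1$. By Lemmas \ref{desc} (3) and \ref{fol} (1),
it is enough to find, in that case, a foliation on $\C^k$ invariant under $N$ and under the deck germs along $M$.

{\bf Case (1)} $c \ge 1$. The subbundle in \ref{choice} (b) is integrable. Near any point of $M$, it has $c$ independent
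real-valued real-analytic first integrals. These are CR functions, so they extend holomorphically, and they define a foliation
of codimension $c \le e \le k-1$ near that point. This germ of foliation depends only on $M$.
So the germ at $0$ extends to $\C^k$ by means of $N$, and the result has the required invariance.

{\bf Case (2)} $c = 0$. If all weights were equal, the $\rho_i$ would be linear, and we would have $c = e \ge 1$.
So some coordinates have non-maximal weight. Their common level sets form a foliation which is preserved by $\cA$.
Now apply Proposition \ref{rat}. This proves Theorem \ref{Thgen}.

\begin{setup}
{\bf Proof of Theorem \ref{Thhyp}}
\end{setup}

Let $e = 1$ and $r = k-1 \ge 1$. By Proposition \ref{nondeg}, $M$ is not Levi-flat. So $c = 0$, and all deck germs lie in $\Gamma$.

Let $\rho := \rho_1$ have weight $a$. Its pluriharmonic terms add up to $\im w$, where $w$ is a homogeneous holomorphic polynomial with
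$dw(0) \ne 0$. Take $w$ as the last coordinate. Then
$$\rho = \im w - P(z, \bar z),$$
where $P \ne 0$ has no pluriharmonic terms, and so involves only coordinates of weight $< a$.
By Proposition \ref{nondeg}, every $z_j$ occurs in $P$. Thus $w$ is the only coordinate of maximal weight,
and each $\delta \in \cA$ has the form
$$\delta(z, w) = (\alpha(z), \ \kappa(\delta) w + \beta(z)),$$
with $\kappa$ a character. If $\delta$ preserves $M$, then $\kappa(\delta)$ is real and $\rho \circ \delta = \kappa(\delta)\rho$.
Replacing $f$ by its square, we may assume $\lambda := \kappa(N) > 1$.

Every element of $\Gamma_{\infty}$ has a conjugate by a power of $N$ which maps $B'$ into $B$, by Lemma \ref{bdd}.
So $\kappa$ is bounded on $\Gamma_{\infty}$, by Cauchy's inequality, and takes there only the values $\pm 1$.
Let $\cG$ be the closure of $\Gamma_{\infty}$ in $\cA$. It is a real Lie group normalized by $N$, and it preserves $M$ and $\Psi^*T$.
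Put $\tau_t(z, w) := (z, w + t)$.

\begin{claim}\label{trans}
$ $
\begin{itemize}
\item[(1)] $\tau_t \in \cG$ for all real $t$.
\item[(2)] If $h$ is a continuous function on $X$ with $h \circ f = d h$, then $h \circ \Psi = \chi(\rho)$ for a continuous function $\chi$.
If $\kappa$ takes the value $-1$ on $\Gamma$, then $\chi$ is even.
\end{itemize}
\end{claim}

\begin{proof}
Fix a good point $x_0$, and let $y \in M \cap B'$. By (F3), there are points $y_n \to y$ with $\Psi(N^n y_n) = \Psi(x_0)$.
So some $\delta_n \in \Gamma_{\infty}$ sends $N^{-n}x_0$ to $y_n$. By Lemma \ref{bdd} (1), both $\delta_n$ and $\delta_n^{-1}$ are bounded.
A subsequence converges to an element of $\cG$ sending $0$ to $y$. The orbit $\cG \cdot 0$ is $N$-invariant, so it equals $M$.
As $M$ is connected, the identity component $\cG^0$ is transitive on $M$.

(1) The Lie algebra of $\cG$, viewed as a real space of holomorphic vector fields, thus contains a field with value $\partial/\partial w$ at $0$.
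This algebra is stable under $N$, so it is graded by weight. The component of weight $-a$ of that field is $\partial/\partial w$ itself.

(2) The function $h \circ \Psi$ is $\Gamma$-invariant and is multiplied by $d$ under $N$. So it is invariant under $\Gamma_{\infty}$,
and hence under $\cG$. The group $\cG^0$ commutes with all $\tau_t$, $t \in \C$, so it is transitive on each level set of $\rho$.
The last assertion follows from $\rho \circ \delta = \kappa(\delta)\rho$.
\end{proof}

\begin{claim}\label{sign}
$\kappa = 1$ on $\Gamma$.
\end{claim}

\begin{proof}
{\bf Case (1)} $D \ne \emptyset$. Suppose that the claim fails. Then $g \circ \Psi = \chi(\rho)$ with $\chi$ even and non-constant,
and $\chi(0) = 0$. Restricting to a line $z = \text{const}$, we see that $\chi$ is convex.
So the pseudoconvex set $\{g \circ \Psi < 1\}$ is a slab $\{|\rho| < s\}$ with $0 < s < \infty$.
It is bounded on opposite sides by two translates of $M$. Hence $M$ is Levi-flat, a contradiction.

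{\bf Case (2)} $D = \emptyset$. Let $x \in \C^k$. Each local component at $(x, x)$ of the set $\{\Psi(y) = \Psi(y')\}$ has dimension $k$
and contains pairs of good points. So it lies in the graph of an element of the stabilizer $\Gamma_x$.
Thus $\Gamma_x$ is finite, and near $x$ the map $\Psi$ is the quotient by $\Gamma_x$. Since $X$ is smooth, the
Chevalley--Shephard--Todd theorem shows that $\Gamma_x$ is generated by elements fixing a hypersurface pointwise.

If such an element had $\kappa = -1$, this hypersurface would be $2w = \beta(z)$, and so $\alpha = \mathrm{id}$.
Then $\rho \circ \delta = -\rho$ would give $2P = \im \beta$, which is impossible. So $\kappa = 1$ on $\Gamma_x$,
and $\partial/\partial w$ descends to a germ of holomorphic vector field at $\Psi(x)$.
Up to sign, this germ depends only on $\Psi(x)$. Now $X$ is simply connected, because $E$ has codimension $\ge 2$.
So there is a vector field $V$ on $X$ with $d\Psi(\partial/\partial w) = \pm V \circ \Psi$. The sign is constant by analyticity, and the claim follows.
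\end{proof}

By Claim \ref{sign}, $\tau_t$ commutes with $\Gamma$. Lemma \ref{desc} (2) gives automorphisms $\phi_t$ of $X$, for $t \in \C$, with
$$\phi_t \circ \Psi = \Psi \circ \tau_t, \qquad f \circ \phi_t = \phi_{\lambda t} \circ f.$$
Every orbit of this flow meets $J$, since every line $z = \text{const}$ meets $M$.

\begin{claim}\label{flow}
There are a decomposition $\C^{k+1} = V_1 \oplus V_2$ and real numbers $b_1 < b_2$ such that
$\phi_t = [e^{ib_1t}x : e^{ib_2t}y]$ and $F = (F_1(x), F_2(y))$.
\end{claim}

\begin{proof}
Let $t$ be real. By Claim \ref{trans} (1), $\phi_t^*T = T$ on $X$. For a linear form $\ell$, put $L_{\ell} := \log|\ell| - G$.
If $\{\ell = 0\}$ meets $X$, then $L_{\ell} \circ \phi_t$ is $T$-psh and bounded above on $X$, so it extends to $\P^k$.
The current $T + dd^c(L_{\ell} \circ \phi_t)$ has mass one, and has Lelong number $\ge 1$ along a hypersurface of $X$.
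By Siu's theorem it is a hyperplane. So $L_{\ell} \circ \phi_t = L_{\ell'}$ for a linear form $\ell'$.
Letting $\ell$ run through a basis, we see that $\phi_t$ is linear.

A suitable lift of $\phi_t$ preserves $G$. So the real one-parameter group $(\phi_t)$ is bounded. Hence
$\phi_t = [e^{ib_1t}x_1 : \cdots : e^{ib_st}x_s]$, with $x_j$ in a subspace $V_j \ne 0$, $b_1 < \dots < b_s$ and $s \ge 2$.
By analytic continuation, this formula holds for all $t \in \C$.

Give the coordinates on $V_j$ the degree $b_j$. As $f \circ \phi_t = \phi_{\lambda t} \circ f$, the component $F_j$ of $F$ has pure degree
$\lambda b_j + b$, for a constant $b$. All these degrees lie in $[db_1, db_s]$. Both endpoints occur, since $F$ vanishes
on neither $V_1$ nor $V_s$. Thus $F_1$ depends only on $x_1$, $F_s$ depends only on $x_s$, and neither has a non-trivial zero.
Let $G_1, G_s$ be their Green functions. By Lemma \ref{pot} (1),
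\begin{equation}\label{GG}
G_1(x_1) = G(x_1, \dots, x_s) = G_s(x_s) \quad \text{over } J.
\end{equation}
Suppose $s \ge 3$, and write $b_2 = \theta b_1 + (1-\theta)b_s$. The function
$\|x_2\| \, \|x_1\|^{-\theta} \|x_s\|^{\theta - 1}$ is constant on the orbits of the complex flow, and is bounded on $J$ by \eqref{GG}.
So it is bounded on the dense set $X$, which is absurd. Hence $s = 2$.
\end{proof}

Let $f_i$ be the endomorphism of $\P(V_i)$ given by $F_i$, with Green current $T_i$ and equilibrium measure $\mu_i$.
We have $G = \max(G_1, G_2)$. Put $h := G_1(x) - G_2(y)$. It vanishes on $J$ by \eqref{GG}, and
$h \circ \phi_t = h + (b_2 - b_1)\im t$. So $h$ is continuous on $X$, and
$$h \circ \Psi = (b_2 - b_1)\rho.$$
In particular, $h$ is real-analytic with $dh \ne 0$, near $p$ and near every point of $X \setminus \PC$.
Let $\pi_i : X \to \P(V_i)$ be the projections. Then $T_i$ is a real-analytic form near $\pi_i(p)$.

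For general $q \in X$, the map $\pi_i$ sends $f^{-n}(q)$ onto $f_i^{-n}(\pi_i(q))$, with fibres of equal cardinality.
So $\pi_{i*}\mu = \mu_i$ by (F3), and $\pi_i(p) \in \operatorname{Supp}\mu_i$. Therefore $T_i$ is strictly positive on a dense open
subset of a neighbourhood of $\pi_i(p)$. By (F6), {\it every endomorphism of $\P(V_i)$ with Green current $T_i$ is Latt\`es}.
Also, $dd^c h = \pi_1^*T_1 - \pi_2^*T_2$, so $dd^c P$ has rank $k-1$ for general $z$.

It remains to pass from $f$ to $f_0$. By Claim \ref{trans} (2), we have $h \circ f_0 = \chi(h)$ for a function $\chi$ on $\R$.
Each level set of $h$ contains a point $q \notin \PC$ with $f_0(q) \notin \PC$ at which $dd^c h$ has rank $k-1$.
So $\chi$ is real-analytic. Since $(dd^c h)^k = 0$ near $q$ and near $f_0(q)$, we get
$$0 = (dd^c \chi(h))^k = k \, \chi'(h)^{k-1}\chi''(h) \, dh \wedge d^c h \wedge (dd^c h)^{k-1}.$$
The last form does not vanish at $q$. Hence $(\chi')^k$ is constant, and $\chi$ is affine.
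As $\chi(0) = 0$ and $h \circ f = d h$, we obtain $h \circ f_0 = \pm d_0 h$.

Let $(A, B)$ be the lift of $f_0$ of which $F$ is a power. We now have
$$G_1(A) - G_2(B) = \pm d_0 (G_1 - G_2), \qquad \max(G_1(A), G_2(B)) = d_0 \max(G_1, G_2).$$
With the plus sign, $G_1(A(x, y)) = d_0 G_1(x)$ and $G_2(B(x, y)) = d_0 G_2(y)$.
So the polynomial map $A$ is bounded in $y$, hence independent of $y$, and likewise $B$ is independent of $x$.
With the minus sign, $A = A(y)$ and $B = B(x)$ in the same way.
The maps $A, B$ in the first case, and $A \circ B$, $B \circ A$ in the second, have Green currents $T_1, T_2$.
Thus $f_0$ is a join of two Latt\`es maps.

Conversely, let $f$ be such a join. Replacing $f$ by its square, we may assume $f = [F_1(x) : F_2(y)]$ with $f_1, f_2$ Latt\`es.
By Lemma \ref{pot} (1), $J$ lies in $\{G_1(x) = G_2(y)\}$, which is a circle bundle over $\P(V_1) \times \P(V_2)$.
Take $q \in J$. The set $f^{-n}(q) \subset J$ is invariant under multiplication of $x$ by the $d^n$-th roots of unity.
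It projects onto a whole fibre of $(f_1 \times f_2)^n$, and these fibres become dense as $n \to \infty$.
So $J = \{G_1(x) = G_2(y)\}$. By (F6), the $G_i$ are real-analytic on dense open sets, and the derivative of $G_1 - G_2$ along the
scaling of $x$ is non-zero. Hence $J$ is somewhere a smooth hypersurface. This proves Theorem \ref{Thhyp}.

\begin{setup}
{\bf Proof of Theorem \ref{ThP2}}
\end{setup}

By Theorem \ref{Threal}, either $m = 2$ and (1) or (2) holds, or $m = 3$.
In the latter case, Theorem \ref{Thhyp} applies with $\dim V_1 = 2$ and $\dim V_2 = 1$.
The two summands cannot be interchanged, so (3) holds after scaling the last coordinate.

\end{document}
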